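# Convergence in law for the directed polymer martingale at the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The normalized partition function $W_N$ of a directed polymer in dimension $d\ge3$ is a martingale, and its limit $W_\infty$ is positive exactly when the inverse temperature satisfies $\beta\le\beta_c$. We consider the case $\beta=\beta_c$, for a bounded environment. We prove that
$$(\log N)^{\frac d{d+2}}\,(W_\infty-W_N)$$
converges in law to $W_\infty$ times an independent stable variable of index $1+2/d$. The Lévy measure of this variable is $\frac4d z^{-2-2/d}\,dz$, whatever the law of the environment. We also show that $\mathbb E[W_N^{1+2/d}]$ is asymptotic to a multiple of $\log N$. This gives a sharp form of the critical case of a conjecture of Junk and Lacoin.

## 1. Model and results

### 1.1. The partition function

Let $d\ge3$ and let $(\omega_{n,x})_{n\ge0,x\in\mathbb Z^d}$ be i.i.d., bounded and non-constant. Given $\beta>0$, set $\zeta_{n,x}=e^{\beta\omega_{n,x}}/\mathbb E e^{\beta\omega_{n,x}}$. Let $P$ be the transition matrix of the simple random walk, $g_n=\delta_0P^n$ its heat kernel, and $A_n(x,y)=P(x,y)\zeta_{n,y}$. For a row vector $v\in\ell^1(\mathbb Z^d)$, with $\ell^1$ norm $\|v\|$, we set
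$$v_n=vA_1\cdots A_n,\qquad \hat W_n=\delta_0A_1\cdots A_n,\qquad W_n=\|\hat W_n\|.$$
The layer $n=0$ of the environment is only an auxiliary one.

The partition function $W_n$ is a martingale for $\mathcal F_n=\sigma(\omega_{k,x}:k\le n)$. There is $\beta_c\in(0,\infty]$ such that its limit $W_\infty$ is positive for $\beta<\beta_c$ and zero for $\beta>\beta_c$ [CY]. We are interested in the speed of this convergence.

### 1.2. The case of the $L^2$ phase

The martingale is bounded in $L^2$ below a threshold $\beta_2$, which is strictly smaller than $\beta_c$ when it is finite. There the answer is known.

**Theorem A** ([CL, CN]). *If $\beta<\beta_2$, then $N^{(d-2)/4}(W_\infty-W_N)$ converges in law to $W_\infty$ times an independent centered Gaussian variable.*

### 1.3. What is known at the critical point

From now on we assume that $\beta_c<\infty$, and we set
$$\beta=\beta_c,\qquad p=1+\frac2d .$$
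We use two results of Junk and Lacoin.

**Theorem B** ([JL1], [JL2, Theorem 2.1 and Remark 2.2]). *The martingale converges in $L^1$, and $W_\infty>0$. As $u\to\infty$,*
$$\mathbb P(W_\infty>u)\asymp\mathbb P\big(\sup_nW_n>u\big)\asymp u^{-p}.$$

The second is their local limit theorem, of which we need only the following $L^1$ form.

**Theorem C** ([JL3]). *With $r=\lfloor n/3\rfloor$,*
$$\lim_{n\to\infty}\mathbb E\sum_y\big|\hat W_n(y)-W_r\,g_n(y)\,(\mathbf 1A_{n-r+1}\cdots A_n)(y)\big|=0 .$$

### 1.4. Our main results

Let $\mathcal S$ be independent of the environment, with
$$\mathbb E e^{i\lambda\mathcal S}=\exp\Big(\frac4d\int_0^\infty\big(e^{i\lambda z}-1-i\lambda z\big)\frac{dz}{z^{1+p}}\Big).$$

**Theorem 1.1.** *For every real random variable $\xi$ which is a function of the environment,*
$$\Big(\xi,\ (\log N)^{\frac d{d+2}}(W_\infty-W_N)\Big)\ \Longrightarrow\ (\xi,\ W_\infty\,\mathcal S)\qquad\text{as }N\to\infty .$$

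**Theorem 1.2.** *The limit $C_0=\lim_{u\to\infty}u^p\,\mathbb P(W_\infty>u)$ exists in $(0,\infty)$, and*
$$\mathbb E\big[W_N^{1+2/d}\big]\sim\frac{d+2}4\,C_0\log N .$$

**Remark 1.3.** No formula is known for $\beta_c$. Nevertheless the rate, the index and the scale of $\mathcal S$ are explicit and depend only on $d$.

### 1.5. A review of related results

*Below $\beta_2$.* Besides Theorem A, the spatial averages of the partition function have Gaussian fluctuations [CNN, LZ].

*Between $\beta_2$ and $\beta_c$.* Let $p^*$ be the tail exponent of $W_\infty$. Spatial averages fluctuate on the scale $N^{-\frac d2+\frac{d+2}{2p^*}+o(1)}$ [J2, JL2], and a stable limit is predicted in [J2]. A local limit theorem [J3] and a comparison with the logarithm of the partition function [JN] were obtained when $p^*>1+2/d$.

*At $\beta_c$.* The above exponent vanishes, and to our knowledge no rate of convergence was known. Junk and Lacoin ask what distinguishes $\beta_c$ from the rest of the weak disorder phase [JL2, Question (B)]. They also conjecture that $\mathbb E[W_N^p]=N^{o(1)}$ at $\beta_c$ [JL2, Section 2.5], and prove the bound $CN$. Theorem 1.1 gives an answer to the question. Theorem 1.2 proves this case of the conjecture for bounded environments.

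*The method.* Our use of a bracket follows the work of Lacoin [L] on complex Gaussian multiplicative chaos. There, the limit law is read off the bracket of a martingale. Conditioning at a nearby scale splits each increment of the bracket into a local factor and a slow factor. The local factors average out, and the slow one remains as a random intensity.

Our splitting is analogous, with two differences. The local factors obey no law of large numbers, so we record their sizes, which produces a Lévy measure. Also, the slow factor is a copy of the object under study, so the splitting yields a closed equation.

This equation is of the type met at criticality in the Derrida–Retaux model [DR, HMP], although we use no result on that model. Averaging out a strip of the environment is a standard device in polymer local limit theorems (see [J3]), and our use of hitting times follows [J1, JL2].

### 1.6. Open questions

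We expect both theorems to hold for unbounded environments with exponential moments. Our computation also suggests that diffusive spatial averages of $W_N$ fluctuate on the smaller scale $(\log N)^{-2d/(d+2)}$. We prove neither statement.

**Notation.** We fix $B\ge2$ with $1/B\le\zeta\le B$, and write $\|v\|_q$ for the $\ell^q$ norm. We set $Z(v)=\lim_n\sum_xv_n(x)$, which is linear in $v$. The same quantity computed from the environment after time $k$ is $Z^{(k)}(v)$. Finally
$$m_q(n)=\mathbb E[W_n^q],\qquad m_q=\mathbb E[W_\infty^q],\qquad \alpha_q(n)=\mathbb E\|\hat W_n\|_q^q .$$
By Theorem B, $m_q\asymp1/(p-q)$ for $1\le q<p$. The constants $c,C$ may change from line to line.

## 2. Decomposing the proof

### 2.1. The tail constant of a diffuse initial condition

Our first tool is a renewal theorem which is uniform in the initial condition.

**Proposition 2.1.** *There is a nondecreasing, translation invariant function $h$ of the nonnegative vectors of $\ell^1$ such that $h^{1/p}$ is sublinear, $\mathbb Eh(v_1)=h(v)$ and $0<h(\delta_0)<\infty$. As $u\to\infty$, uniformly over probability vectors $v$,*
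$$(p-1)u^{p-1}\,\mathbb E(Z(v)-u)_+=(1+o(1))\,h(v)+O(1/u).\tag{2.1}$$

By the monotone density theorem, $C_0$ exists and equals $h(\delta_0)$. Doob's inequality and integration in $u$ give, for $u\ge1$ and as $\eta\downarrow0$,
$$\mathbb P\big(\sup_n\|v_n\|>u\big)\le C\,\frac{h(v)+1/u}{u^{p}},\qquad \eta\,\mathbb E Z(v)^{p-\eta}=(p+o(1))h(v)+O(\eta).\tag{2.2}$$

For $t>0$, let $n_t$ be the smallest even integer larger than $e^{2t/d}$. Let $\Lambda_t$ be the set of even sites with $|x|\le e^{t/d}$. Thus $e^t$ is the order of the volume explored in time $n_t$. We set
$$Y_t=Z(g_{n_t}),\qquad H(t)=h(g_{n_t}).$$
By Jensen's inequality $Y_t$ decreases in the convex order, so $H$ is nonincreasing.

**Proposition 2.2.** *There is $\kappa\ge1$ such that $t^{-\kappa}\le H(t)\le t^{-2/3}$ for large $t$.*

### 2.2. The bracket

All asymptotic notation below refers to a parameter $T\to\infty$. We set
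$$\eta=T^{-6\kappa^2},\quad q=p-\eta,\quad w=(\log T)^2,\quad D=w^3,\quad\Delta=T^{1/5}.$$
A *scale* is a number in $[cT,CT^{5\kappa}]$. Estimates are uniform over scales, for any fixed $c$ and $C$. A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(e^{-cw})$. This property survives multiplication by powers of $T$.

By (2.2) and Proposition 2.2,
$$G(t):=\mathbb E[Y_t^q]\sim pH(t)/\eta .\tag{2.3}$$
An interval $[t,t']$ is *quiet* if $G(t)\le(1+1/\log T)\,G(t')$.

For a function $\phi$, let
$$\Psi_\phi(z,s)=\mathbb E\phi\big(s+z(\zeta-1)\big)-\phi(s).$$
Let $\chi(x)=\zeta_{0,x}$ if $x$ precedes $0$ in lexicographic order, and $\chi(x)=1$ otherwise. The variable $Z(g_{n-1})$ has the law of $Z(\zeta_{0,\cdot}\,g_n)$. Revealing the $\zeta_{0,x}$ in lexicographic order gives a martingale which starts from $Z(g_n)$. Its Doob decomposition, followed by a translation, yields
$$\mathbb E\phi(Z(g_{n-1}))-\mathbb E\phi(Z(g_n))=\sum_x\mathbb E\,\Psi_\phi\Big(g_n(x)W_\infty,\ Z\big(\chi\,g_n(x+\cdot)\big)\Big).\tag{2.4}$$
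The right side is the discrete form of the bracket weighted by $\phi''$.

We write $\Psi$ for $\Psi_\phi$ when $\phi(s)=s^q$. On $0<z\le s$, this function is homogeneous of degree $q$ and convex in $s$. Moreover
$$\Psi(z,s)\asymp z^2s^{q-2}\le z^q,\qquad -\partial_s\Psi(z,s)\asymp z^2s^{q-3}.\tag{2.5}$$
Let $\mathsf b=\frac2d\lim_nn\|g_n\|_p^p$, and define
$$S_a=Z(\chi\mathbf 1_{\Lambda_a}),\qquad j(a)=\mathbb E\Psi(W_\infty,S_a),\qquad \mathfrak m(da)=-\mathsf b\,\frac{dj(a)}{G(a)} .$$
Since $j$ is nonincreasing, $\mathfrak m$ is a positive measure. We evaluate (2.4) first for the power function, and then for test functions.

**Proposition 2.3.** *Every interval of length at most $T^{1/4}$ is quiet, and $j(t)\le CT^{-1/3}G(t)$. For $t\le t'$,*
$$G(t)-G(t')=\mathsf b\int_t^{t'}j(a)\,da+o(G(t)).\tag{2.6}$$

A *test function* is a $C^2$ function $\phi$ such that $\phi''$ has compact support. We set
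$$\mathcal L\phi(x)=\int_0^\infty\big(\phi(x+z)-\phi(x)-z\phi'(x)\big)\frac{dz}{z^{1+p}} .$$

**Proposition 2.4.** *Fix a test function $\phi$. Let $\varepsilon\in[1/T,e^w]$ satisfy $\mathbb E|Y_a-1|\le C\varepsilon$, and set $X_t=(Y_t-1)/\varepsilon$. Let $I=(a,a+\Delta]$, and let $\partial I$ be the part of $I$ within distance $5D$ of its endpoints.*

*(i) For $a+3D\le t\le t'\le a+\Delta-3D$,*
$$\varepsilon^p|\mathbb E\phi(X_t)-\mathbb E\phi(X_{t'})|\le C\,\mathfrak m(I)+\mathrm{negl}.$$

*(ii) Suppose also that the laws of $X_s$, $s\in I$, are within Lévy distance $o(1)$ of the law of $X_a$. Then for $t=a+3D$ and $t'=a+\Delta-3D$,*
$$\varepsilon^p\big(\mathbb E\phi(X_t)-\mathbb E\phi(X_{t'})\big)=\mathfrak m(I)\big(\mathbb E\mathcal L\phi(X_a)+o(1)\big)+O\big(w\,\mathfrak m(\partial I)\big)+\mathrm{negl}.$$

### 2.3. Computing $H$ from Propositions 2.3 and 2.4

Informally, Proposition 2.4 gives $\mathfrak m=-p\,dH$, while Proposition 2.3 gives $\mathfrak m=(H''/H)\,dt$. Hence $H''=-pHH'$, and $H'=-\frac p2H^2$.

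**Proposition 2.5.** *We have $H(t)\sim2/(pt)$. For scales $t\le t'$,*
$$\mathfrak m((t,t'])=2/t-2/t'+o(1/t).$$

*Proof.* Take $\varepsilon=e^w$, so that $X_t\to0$ in $L^1$. Take $\phi\ne0$ vanishing on $(-\infty,1]$, with $\phi''\ge0$ supported in $[1,2]$. By (2.1),
$$\varepsilon^p\,\mathbb E\phi(X_t)\sim pH(t)\mathcal L\phi(0).$$
We integrate Proposition 2.4(ii) over $a\in[t,t']$. Since intervals of length $\Delta$ are quiet, we get
$$\frac1\Delta\int_t^{t'}\mathfrak m((a,a+\Delta])\,da=p\big(H(t)-H(t')\big)+o(H(t))+O(T^{-1/6})\,\mathfrak m((t,t'+\Delta]).\tag{2.7}$$
Let $x(t)=\mathfrak m((t,t+\Delta])/H(t)$, which is at most $T^C$. On the interval $[t-\Delta,t+\Delta]$, (2.7) gives
$$x(t)\le o(1)+CT^{-1/6}\max_{|s-t|\le\Delta}x(s).$$
A bounded number of iterations shows that $x(t)=o(1)$. Thus (2.7) becomes
$$\mathfrak m((t,t'])=p\big(H(t)-H(t')\big)+o(H(t)).\tag{2.8}$$

Let $t\in[T,T^{3/2}]$ and $t_*=T^{5\kappa}$. By Propositions 2.2 and 2.3, both $H(t_*)$ and $\eta j(t_*)$ are $o(H(t)^2)$. We cut $(t,t_*]$ at the points where $H$ crosses the multiples of $\delta H(t)$, apply (2.8) to each piece, and let $\delta\to0$. The jumps of $H$ are $o(H)$, so
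$$\mathsf b\eta\,j(t)=(p+o(1))\int_{(t,t_*]}H\,d\mathfrak m+o(H(t)^2)\sim\frac{p^2}2H(t)^2 .$$
Inserting this in (2.6), with $T=t$, gives
$$H(t)-H(t')=\frac p2\int_t^{t'}H^2+o(H(t))\qquad\text{for }t\le t'\le t^{3/2}.$$
Concatenating boundedly many intervals extends this to $t'=t^{4\kappa}$. Proposition 2.2 then extends it to $t'=\infty$.

So $R(t)=\int_t^\infty H^2$ satisfies $H\sim\frac p2R$, and hence $(1/R)'\to p^2/4$. This gives $H(t)\sim2/(pt)$. The second claim follows from (2.8). ∎

### 2.4. The stable limit for a diffuse initial condition

**Proposition 2.6.** *The variable $T^{1/p}(Y_T-1)$ is bounded in $L^1$. It converges to the centered stable law with Lévy measure $2z^{-1-p}dz$ on $(0,\infty)$.*

*Proof.* The function $e(t)=\mathbb E|Y_t-1|$ is nonincreasing, and it tends to $0$ by (3.4) below. Suppose that $\varepsilon\in[1/T,2]$ and $e(T/2)\le C\varepsilon$. Summing Proposition 2.4(i) over overlapping intervals gives
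$$|\mathbb E\phi(X_t)-\mathbb E\phi(X_{t'})|\le C\varepsilon^{-p}\big(1/t-1/t'+o(1/t)\big),\qquad T\le t\le t'\le T^{3/2}.\tag{2.9}$$
We apply this with $T$ replaced by $t,t^{3/2},t^{9/4},\dots$ and with the same $\varepsilon$. Summing, we obtain
$$|\mathbb E\phi(X_t)-\phi(0)|\le C\varepsilon^{-p}/t,\qquad t\ge T.\tag{2.10}$$
Choose $\phi$ with $|x|-\frac18\le\phi(x)\le|x|$, and $\varepsilon=\max(e(T/2),T^{-1/p})$. Then$$e(T)\le\tfrac18e(T/2)+CT^{-1/p},$$
and therefore $e(T)\le CT^{-1/p}$.

Now take $\varepsilon=T^{-1/p}$. By tightness and (2.9), along a subsequence the laws of $X_{T/s}$ converge to laws $\pi_s$, locally uniformly in $s\in(0,1]$. Integrate Proposition 2.4(ii) in $a$, and use Proposition 2.5 and (2.10). For $\phi\in C_c^2$ this gives
$$\pi_s(\phi)=\phi(0)+2\int_0^s\pi_r(\mathcal L\phi)\,dr .$$
By truncation the identity holds for $\phi(x)=e^{i\lambda x}$, which is an eigenfunction of $\mathcal L$. This identifies $\pi_1$. ∎

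### 2.5. Organization of the paper

- Section 3 collects preliminary estimates.
- Section 4 splits the bracket into a local and a slow factor.
- Sections 5 and 6 prove Propositions 2.3 and 2.4.
- Section 7 deduces the two theorems.
- Appendix A proves Proposition 2.1. Appendix B proves Lemma 3.1 and Proposition 2.2. The appendices rely only on Theorem B and on (3.1)–(3.5).

## 3. Technical preliminaries

### 3.1. Moment estimates

In this subsection $q\in(1,2]$ is arbitrary. We have
$$\mathbb E\|v_n\|^q\le m_q(n)\|v\|^q,\qquad\mathbb E\|v_n\|_q^q\le\alpha_q(n)\|v\|^q,\qquad\mathbb E\|v_n\|_q^q\le Cm_q(n)\|v\|_q^q .\tag{3.1}$$
The first two bounds follow from convexity. For the third, let $A=A_1\cdots A_n$ and $U=\mathbf 1A$. Jensen's inequality gives
$$|v_n(x)|^q\le U(x)^{q-1}\sum_y|v(y)|^qA(y,x).$$
By translation invariance, $\sum_x\mathbb E[U(x)^{q-1}A(y,x)]=\mathbb EU(0)^q\le Cm_q(n)$.

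Next, we have the expansion
$$v_k-vP^k=\sum_{i=1}^k\sum_y(v_{i-1}P)(y)\,(\zeta_{i,y}-1)\,g_{k-i}(\cdot-y).\tag{3.2}$$
For martingale differences, $\mathbb E|\sum\xi_i|^q\le2\sum\mathbb E|\xi_i|^q$ [vBE]. Conditioning on the environment after time $k$, we obtain
$$\mathbb E|Z(v)-Z^{(k)}(vP^k)|^q\le Cm_q^2\,k\,\|v\|_q^q .\tag{3.3}$$

Let $v$ be a probability vector. Partition functions of length $L$ have a finite range of dependence, so
$$\mathbb E|Z(v)-1|\le\mathbb E|W_\infty-W_L|+C_L\|v\|_\infty^{1/2}.\tag{3.4}$$
Let $\tau$ be the first time at which $\|v_n\|\le1/2$. Optional stopping gives $\mathbb E[Z(v);\tau=\infty]\ge1/2$. By uniform integrability, $\mathbb P(\tau=\infty)\ge c$, uniformly in $v$. The number of successive halvings of the mass therefore has a geometric tail, and
$$\mathbb P\big(\inf_n\|v_n\|\le\delta\big)\le C\delta^c .\tag{3.5}$$

We also need a point-to-point bound with a controlled dependence on $q$.

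**Lemma 3.1.** *Let $\gamma=\frac d2(q-1)$. Uniformly for $q$ in a neighborhood of $p$,*
$$\alpha_q(n)\le\big(Cm_q(n)\,n^{(1-\gamma)_+}\big)^C\,n^{-\gamma}.$$

### 3.2. Negligible events

We return to $q=p-\eta$. Then $m_q\le T^C$, and $\alpha_q(n)\le T^C/n$ whenever $1\le n\le n_t$ for a scale $t$.

An event $E$ is *negligible* if $\mathbb E[W_\infty^q;E]$ is. For $E\in\mathcal F_M$, it is equivalent to ask that $\mathbb E[W_M^q;E]$ be negligible. Hölder's inequality with the moment of order $p-\eta/2$ gives
$$\mathbb E[W_\infty^q;E]\le T^C\,\mathbb P(E)^{c\eta}.$$
In particular, events of probability at most $\exp(-e^{cw})$ are negligible.

The walk travels a distance of order $e^{(t+w)/d}$ within time $Cn_t$ with probability at most $\exp(-e^{cw})$. By the same interpolation, such paths make a contribution of negligible $L^q$ norm to a partition function.

### 3.3. Spread vectors

A probability vector $\pi$ on the even sites is *spread between $t$ and $t'$* if
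$$n_t\|\pi\|_q^q\le e^{-w}\qquad\text{and}\qquad\pi(\Lambda_{t'-w}^c)\le e^{-w}.$$

**Lemma 3.2.** *Let $\pi$ be spread between $t$ and $t'$. Set $k=n_t$, $k'=n_{t'}$ and $Y^*=Z^{(k')}(g_{k'})$.*

*(i) The variables $Z(\pi)-Z^{(k)}(\pi P^k)$ and $Z^{(k')}(\pi P^{k'})-Y^*$ have negligible $L^q$ norms. Moreover $h(\pi)\le CH(t)$.*

*(ii) If $[t,t']$ is quiet, then $\mathbb EZ(\pi)^q\sim G(t)$ and $\mathbb E|Z(\pi)-Y^*|^q=o(G(t))$.*

*(iii) If $[t,t'+2w]$ is quiet, then $\|\pi_n\|\to1$ in $L^q$, uniformly in $n\le k'$.*

*Proof.* The first assertion of (i) follows from (3.3) and from $\|\pi P^{k'}-g_{k'}\|=\mathrm{negl}$. By convexity it implies $\mathbb EZ(\pi)^q\le G(t)+\mathrm{negl}$. Then (2.2) bounds $h(\pi)$.

The conditional expectation of $Z(\pi)$ given the environment after time $k'$ is $Z^{(k')}(\pi P^{k'})$. Under the assumption of (ii), the variables $Z(\pi)$, $Y^*$ and $(Z(\pi)+Y^*)/2$ therefore have asymptotically equal $L^q$ norms. Uniform convexity of $L^q$ proves (ii).

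For (iii) it is enough to take $n=k'$. Let $k''=n_{t'+2w}$. By Section 3.2, the $\ell^1$ norm of $\pi_nP^{k''}-\|\pi_n\|g_{k''}$ is negligible in $L^q$. Averaging out the layers in $(n,n+k'']$ gives
$$G(t)+\mathrm{negl}\ \ge\ \mathbb E\|\pi_n\|^q\,G(t'+2w).$$
So $\mathbb E\|\pi_n\|^q\to1$. Since $\mathbb E\|\pi_n\|=1$, uniform convexity applies again. ∎

**Lemma 3.3.** *Let $r$ be a scale. Consider boundedly many nonzero $\mathcal F_0$-measurable vectors $v\ge0$, each supported in $\Lambda_y$ for some scale $y=y(v)$. There is a deterministic even time $M\in[n_r,2n_r]$ with the following property. Outside a negligible event, every probability vector $\pi\le e^wv_M/\|v_M\|$ is spread between $r-3dw$ and $\max(r,y)+2w$.*

*Proof.* Let $\bar v_n=v_n/\|v_n\|$ and $\mathcal A=\sum_{n\le2n_r}\|\bar v_n\|_q^q$. Splitting the sum at the halving times of the mass gives
$$\mathbb E\mathcal A\le C\sum_{n\le2n_r}\alpha_q(n)\le T^C$$
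for every initial vector. By the Markov property, $\mathbb E\mathcal A^k\le k!\,T^{Ck}$ (Khas'minskii's lemma). Hölder's inequality with $k\asymp1/\eta$ then gives $\mathbb E[W_\infty^q\mathcal A]\le T^C$.

We may therefore choose $M$ so that $n_r\,\mathbb E[W_\infty^q\|\bar v_M\|_q^q]\le T^C$ for all our vectors. The event $n_r\|\bar v_M\|_q^q>e^{2w}$ is then negligible. By (3.5) and Section 3.2, so is the event $\bar v_M(\Lambda^c_{\max(r,y)+w})>e^{-2w}$. ∎

## 4. Factorizing the bracket

Throughout this section, $[a-D,a+D]$ is quiet. We fix boundedly many scales $y\in[a+D,a+T]$, one of which is $a+D$. Given a time $M$, set
$$\sigma_y=\|(\chi\mathbf 1_{\Lambda_y})_M\|,\qquad\sigma=\sigma_a,\qquad\rho=\frac{W_M}\sigma,\qquad V=\frac{W_\infty}{W_M},\qquad V_y=\frac{S_y}{\sigma_y}.$$
The pair $(W_M,\sigma)$ is the local factor, and $V$ is the slow one.

### 4.1. Separating the two factors

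**Proposition 4.1.** *There is an even $M\le n_{a+D/2}$ such that the following hold outside a negligible event.*

*(a) $S_a=\sigma V(1+\mathrm{negl})$.*

*(b) The vector $\hat W_M/W_M$ is spread between $a-D$ and $a+D$. The vector $(\chi\mathbf 1_{\Lambda_y})_M/\sigma_y$ is spread between $a-D$ and $y+D$.*

*(c) Let $Q=[0,M]\times\{|x|\le\frac12e^{(a+D)/d}\}$. Erase the paths from $\Lambda_a$ which leave $Q$ before time $M$, and the paths from outside $\Lambda_{a+D}$ which meet $Q$. The total erased weight is at most $\exp(-e^w)$.*

*(d) $\sigma\ge e^{a-w}$, $\sigma_y\ge e^{y-w}$ and $\sigma_y-\sigma_{a+D}\le e^{y+w}$.*

After the erasure in (c), the pair $(W_M,\sigma)$ is independent of all partition functions started outside $\Lambda_{a+D}$.

*Proof.* Let $v=\chi\mathbf 1_{\Lambda_a}$, and let $r_i=a+5iw$ for $0\le i\le\lceil w\rceil$. Apply Lemma 3.3 at the scale $r_i$ to $\delta_0$, to $v$ and to the vectors $\chi\mathbf 1_{\Lambda_y}$. This gives times $M_i$. We let $M$ be the last one, and (b) follows.

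To prove (a), consider the vectors
$$U_i=\hat W_{M_i}-W_{M_i}\,v_{M_i}/\|v_{M_i}\|,$$
whose coordinates sum to zero. We claim that
$$\mathbb E\|U_{i+1}\|^q\le\tfrac12\mathbb E\|U_i\|^q+\mathrm{negl}.\tag{4.1}$$
Let $A=A_{M_i+1}\cdots A_{M_{i+1}}$. The vector $U_{i+1}$ is obtained from $U_iA$ by subtracting the sum of its coordinates times a probability vector. Hence $\|U_{i+1}\|\le2\|U_iA\|$.

By (3.1) we may discard the exceptional event of Lemma 3.3 at time $M_i$. We may also discard the event $\|U_i\|\le2e^{-w}W_{M_i}$. On the remaining event,
$$U_i=\tfrac12\|U_i\|(\pi^+-\pi^-),$$
where $\pi^+$ and $\pi^-$ are spread between $a-D$ and $r_i+2w$.

We now condition on $\mathcal F_{M_i}$, restart time there, and set $n=M_{i+1}-M_i$. Up to a mass $e^{-w}$, both $\pi^\pm$ are carried by even sites at distance $o(\sqrt n)$ from the origin. Theorem C and linearity give
$$\mathbb E\|\pi_n^+-\pi_n^-\|\le\mathbb E\Big|\,\|\pi^+_{\lfloor n/3\rfloor}\|-\|\pi^-_{\lfloor n/3\rfloor}\|\,\Big|+o(1).$$
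The right side is $o(1)$ by Lemma 3.2(iii). The same lemma shows that $\|\pi_n^+\|+\|\pi_n^-\|\to2$ in $L^q$. Thus $\mathbb E\|\pi_n^+-\pi_n^-\|^q=o(1)$, which proves (4.1).

Iterating (4.1), the $\ell^1$ norm of the last vector $U$ is negligible in $L^q$. Hence $W_\infty-\rho S_a=Z^{(M)}(U)$ is negligible in $L^q$ as well. Since $W_\infty=\rho\sigma V$, this implies (a).

The expected weight erased in (c) is at most $\exp(-e^{cD})$. So (c) follows from Section 3.2.

The variables $W_\infty$ and $\sigma_y$ are increasing functions of the environment. Harris' inequality and (3.5) give
$$\mathbb E[W_\infty^q;\sigma_y<e^{y-w}]\le Cm_qe^{-cw},$$
and the same holds for $\sigma$. The last bound in (d) follows from the independence provided by (c) and from Markov's inequality. ∎

### 4.2. The increments of $j$

Define the finite measure $\nu(E)=\mathbb E[\Psi(W_M,\sigma);E]$. Outside a negligible event, Proposition 4.1(a) gives
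$$\Psi(W_\infty,S_a)=V^q\,\Psi(W_M,\sigma)(1+\mathrm{negl}).$$
Both sides are always at most $CW_\infty^q$. So by Lemma 3.2(ii), for $E\in\mathcal F_M$,
$$\mathbb E[\Psi(W_\infty,S_a);E]=(1+o(1))\,G(a)\,\nu(E)+\mathrm{negl}.\tag{4.2}$$

**Lemma 4.2.** *Up to negligible terms,*
$$j(a+D)-j(y)\le(1+o(1))\,G(a)\,\nu(\sigma\le e^{y+D}).\tag{4.3}$$
*If $[a-D,y+D]$ is quiet, then also*
$$j(a)-j(y)\ge(1-o(1))\,G(a)\,\nu(\sigma\le e^{y-D}),\tag{4.4}$$
*and, for fixed $\delta>0$,*
$$j(a)-j(y)\ge c_\delta\,G(a)\,\nu\big(\sigma_y>(1+\delta)\sigma\big).\tag{4.5}$$

*Proof.* On $\{\sigma\le e^{y+D}\}$ we bound $\Psi(W_\infty,S_{a+D})-\Psi(W_\infty,S_y)$ by $\Psi(W_\infty,S_a)$, and use (4.2).

On the complement, write $S_y-S_{a+D}=(\sigma_y-\sigma_{a+D})V'$, where $\mathbb E[V'^q\mid\mathcal F_M]\le m_q$. By (2.5) and Proposition 4.1, outside a negligible event the difference is at most
$$CW_\infty^q\,\frac{S_y-S_{a+D}}{S_a}\le Ce^{w-D}\,W_M^qV^{q-1}V'.$$
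This has negligible expectation, and (4.3) follows.

Now suppose that $[a-D,y+D]$ is quiet. On the event in Proposition 4.1(b), Lemma 3.2(ii) gives $\mathbb E[|V_y-V|^q\mid\mathcal F_M]=o(G(a))$. Hence (4.2) remains true if we add the restriction $|V_y/V-1|\le\delta'$ on its left side, for any fixed $\delta'>0$.

Under this restriction, $\sigma\le e^{y-D}$ forces $S_y/S_a\to\infty$. Likewise $\sigma_y>(1+\delta)\sigma$ forces $S_y\ge(1+\delta/2)S_a$ when $\delta'$ is small. We conclude with (2.5). ∎

## 5. Proof of Proposition 2.3

*Step 1: Comparing the heat kernel with balls.* Let $s=\frac d2\log n$ be a scale, and let
$$J_n=n\big(\mathbb EZ(g_{n-1})^q-\mathbb EZ(g_n)^q\big).$$
In (2.4), the sites with $|x|>w\sqrt n$ contribute a negligible amount to $J_n$. For the other sites, the local central limit theorem gives $g_n(x+z)=(1+o(1))g_n(x)$ for $z\in\Lambda_{s-w}$. Therefore
$$J_n\le\big(\tfrac d2\mathsf b+o(1)\big)\,j(s-w)+\mathrm{negl}.\tag{5.1}$$

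Fix $K$ and let $|x|\le K\sqrt n$. The sites outside $\Lambda_{s+w}$ carry a mass at most $\exp(-e^{cw})$ for $g_n(x+\cdot)$. So, outside a negligible event,
$$Z(\chi g_n(x+\cdot))\le g_n(x)\big[(1+o(1))S_{s-w}+C_K(S_{s+w}-S_{s-w})\big].\tag{5.2}$$
Taking $K=1$ gives
$$J_n\ge c\,j(s+w)-\mathrm{negl}.\tag{5.3}$$
Taking $K$ large and using the convexity of $\Psi$ in its second argument gives, for any $\delta>0$,
$$J_n\ge\big(\tfrac d2\mathsf b-\delta\big)j(s-w)-C_\delta\big(j(s-w)-j(s+w)\big)-\mathrm{negl}.\tag{5.4}$$

*Step 2: Bounding $j$ after a quiet interval.* Suppose that $[a-D,a+D]$ is quiet, and set $L=T^{1/3}$ and $t=a-D$. We use Section 4 with $y=a+L$, and first show that
$$\nu(\sigma\le e^{a+2L})\le CH(t)L .\tag{5.5}$$
Let $\phi$ vanish near $0$, with $\phi''(u)=u^{q-2}\mathbf 1\{e^w\le u\le e^{3L}\}$. By (2.1), $\mathbb E\phi(Y_t)\le CH(t)L$.

We bound $\mathbb E\phi(Y_t)$ from below using (2.4), whose terms are nonnegative. We keep the terms with $n_t<n\le2n_t$ and $|x|\le\sqrt n$, for which $g_n(x)\asymp e^{-t}$. Consider the event
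$$\{\sigma\le e^{a+2L},\quad W_M\ge e^{a-2w},\quad\tfrac12\le V\le2\}.$$
On it, up to a negligible event, the second argument of $\Psi_\phi$ lies between $ce^{-t}W_\infty\ge ce^{D-2w}$ and $Ce^{-t}S_a\le Ce^{2L+D}$. In this range $\Psi_\phi$ is a constant multiple of $\Psi$. So each term is at least $ce^{-qt}\Psi(W_M,\sigma)$. The number of terms is of order $e^{pt}\sim e^{qt}$.

By (3.4) and Proposition 4.1(b), the restriction on $V$ has conditional probability $1-o(1)$. The restriction on $W_M$ removes a negligible $\nu$-mass, since $\rho\le e^{-w}$ when it fails and Proposition 4.1(d) holds. This proves (5.5).

Summing (5.3) gives $j(a+L)\le CG(a)/L$. Together with (4.3), (5.5) and Proposition 2.2, this yields
$$j(a+D)\le CT^{-1/3}G(a).\tag{5.6}$$

*Step 3: All short intervals are quiet.* Since $1\le G\le T^C$, every interval of length $w^5$ contains a quiet interval of length $2D$. So (5.6) gives $j(t+w^5)\le CT^{-1/3}G(t)$ for every scale $t$.

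Let $x_k=G(t_0+2kw^5)$, where $t_0$ is half of the smallest scale under consideration. By (5.1),
$$x_{k+1}-x_{k+2}\le Cw^5T^{-1/3}x_k .$$
For some $k\le C\log T$ we have $x_{k+1}\ge x_k/2$. By induction, all later ratios $x_{i+1}/x_i$ are at least $1-Cw^5T^{-1/3}$. This proves the first two assertions of the proposition.

Finally we sum (5.1) and (5.4) over $n_t<n\le n_{t'}$, with weights $1/n$. The shifts by $w$ and the telescoping term cost at most $C_\delta\,w\,j(t-2w)=o(G(t))$. This proves (2.6). ∎

## 6. Proof of Proposition 2.4

By Proposition 2.3, all the intervals used below are quiet. We apply Section 4 with $y\in\{a+D,\ a+5D,\ a+\Delta-5D,\ a+\Delta\}$. Set
$$E=\{e^{a+4D}<\sigma\le e^{a+\Delta-4D}\},\qquad E'=\{\sigma\le e^{a+\Delta-D}\}.$$
Lemma 4.2 shows that, up to negligible terms,
$$(1-o(1))\,\mathfrak m(I)-C\mathfrak m(\partial I)\le\mathsf b\,\nu(E)\le\mathsf b\,\nu(E')\le(1+o(1))\,\mathfrak m(I),\tag{6.1}$$
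$$\nu\big(\sigma_{a+D}>(1+\delta)\sigma\big)\le C_\delta\,\mathfrak m(\partial I).\tag{6.2}$$

*Step 1: Rewriting the terms of the bracket.* Sums below run over $n_t<n\le n_{t'}$ and over $x$. For each pair $(n,x)$, set
$$s=\frac{g_n(x)\sigma}\varepsilon,\qquad X'=\frac{Z(\chi g_n(x+\cdot))-1}\varepsilon .$$
Define $X^\circ$ like $X'$, but without the starting points in $\Lambda_{a+D}$. By (2.4),
$$\mathbb E\phi(X_t)-\mathbb E\phi(X_{t'})=\sum\mathbb E\,\Xi,\qquad\text{where }\Xi=\Psi_\phi(\rho sV,X').$$
We have $|\Xi|\le C(g_n(x)W_\infty/\varepsilon)^q$. So negligible events, and sites with $|x|>w\sqrt n$, contribute $\varepsilon^{-p}\,\mathrm{negl}$. We ignore them from now on. Then
$$X'=X^\circ+(1+o(1))\,s\,V_{a+D}\,\sigma_{a+D}/\sigma\ \ge\ X^\circ+sV/2 .\tag{6.3}$$
By Proposition 4.1(c), we may treat $X^\circ$ as independent of $(W_M,\sigma)$.

The variable $X^\circ$ is at negligible $L^1$ distance from a copy of $X_r$, where $r=\frac d2\log n$. Indeed, the omitted starting points have negligible mass, and adding or removing disorder in boundedly many layers costs at most $T^C\|g_n\|_q$, as in (3.3). In particular $\mathbb E|X^\circ|\le C$.

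*Step 2: Domination.* Since $\phi$ is affine outside a compact set,
$$|\Psi_\phi(z,X')|\le C\min(z^2,z)\,\mathbf 1\{X'\le C(1+z)\}.$$
By (6.3), if $\Xi\ne0$ then either $\rho\ge c$ or $sV\le C(1+X^\circ_-)$. Fix $\theta\in(2-p,1)$ and let $k(s)=\min(s^2,s^{2-\theta})$. In both cases,
$$|\Xi|\le C\rho^2\,k(sV)\,(1+X^\circ_-)^\theta .\tag{6.4}$$
Given $\mathcal F_M$, the factor $k(sV)$ increases with the environment and the last factor decreases. Harris' inequality decouples them. It still does if $k(sV)$ is multiplied by $\mathbf 1\{V>1+\delta\}$.

By (2.2), (3.4) and Lemma 3.2(i), the conditional law of $V$ is dominated by that of an independent variable $\bar V\ge1$. This variable tends to $1$ in probability, and
$$\mathbb P(\bar V>u)\le C\,(H(a)+1/u)\,u^{-p}.$$
Since $H(a)\Delta\to0$, it follows that
$$\mathbb E[\bar V^p;\,1+\delta<\bar V\le e^{2\Delta}]\to0 .\tag{6.5}$$

We also use $\|g_n\|_r^r\le Cn^{-d(r-1)/2}$, with $r=2$ and $r=2-\theta$. This gives, for $u>0$,
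$$\sum k(g_n(x)u)\le Cu^p\exp\big(-c\,\mathrm{dist}(\log u,[t,t'])\big).\tag{6.6}$$
The terms with $g_n(x)u\notin[1/K,K]$ obey the same bound with an extra factor $K^{-c}$.

Take $u=\sigma\bar V/\varepsilon$, and recall that $\sigma\ge e^{a-w}$ and $\rho^2\sigma^q\asymp\Psi(W_M,\sigma)$. The exponential factor in (6.6) makes the contributions of $(E')^c$ and of $\{\bar V>e^{2\Delta}\}$ negligible. On $E'$ we have $\sigma^p\sim\sigma^q$. Thus
$$\varepsilon^p\sum\mathbb E|\Xi|\le C\nu(E')+\mathrm{negl},$$
and (6.1) proves (i). By (6.5), the part of this sum where $V>1+\delta$ is $o(\nu(E'))+\mathrm{negl}$.

*Step 3: Removing the slow factor.* Let $\Xi'=\Psi_\phi(\rho s,X^\circ+s)$. It satisfies (6.4) with $V=1$. By Step 2, we can restrict both sums to $E'$ and to $s\in[1/K,K]$, and restrict $\Xi$ to $V\le1+\delta$. After multiplication by $\varepsilon^p$, this costs $(CK^{-c}+o(1))\nu(E')+\mathrm{negl}$.

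The remaining terms are bounded by $C\rho^2s^2$, and these bounds add up to at most $C_K\varepsilon^{-p}\Psi(W_M,\sigma)$. Discarding an event therefore costs $C_K$ times its $\nu$-measure. We discard the event where one of
$$V,\qquad V_{a+D},\qquad\sigma_{a+D}/\sigma$$
differs from $1$ by more than $\delta$. By (3.4) and (6.2), its intersection with $E'$ has $\nu$-measure at most $o(\nu(E'))+C_\delta\mathfrak m(\partial I)+\mathrm{negl}$.

On what is left, (6.3) and the uniform continuity of $\phi''$ show that $|\Xi-\Xi'|/(\rho s)^2$ is uniformly small when $\delta$ is small. We let $T\to\infty$, then $\delta\to0$, then $K\to\infty$. Using (6.1) to replace $E'$ by $E$, we obtain
$$\varepsilon^p\sum\mathbb E\,\Xi=\varepsilon^p\sum\mathbb E[\Xi';E]+o(\mathfrak m(I))+O(w\,\mathfrak m(\partial I))+\mathrm{negl}.\tag{6.7}$$

*Step 4: Computing the main term.* We truncate again to $s\in[1/K,K]$. By Step 1 and the assumption of (ii), we may then replace $X^\circ$ by an independent copy of $X_a$.

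For piecewise continuous $f$ with compact support in $(0,\infty)$, the local central limit theorem gives, as $u\to\infty$,
$$u^{-p}\sum_{n\ge1}\sum_xf(g_n(x)u)\to\mathsf b\int_0^\infty f(s)\frac{ds}{s^{1+p}} .$$
We use this with $u=\sigma/\varepsilon$. On $E$, the number $\log u$ lies in $[t+D/2,t'-D/2]$. So by (6.6) the restriction on $n$ does not affect the limit.

Finally, subtract from $\phi$ its tangent at a point $\xi$, and change variables for each value of $\zeta$. This gives
$$\int_0^\infty\Psi_\phi(\rho s,\xi+s)\frac{ds}{s^{1+p}}=\Big(\mathbb E\big(1+\rho(\zeta-1)\big)^p-1\Big)\mathcal L\phi(\xi).$$
On $E$, the first factor on the right, multiplied by $\sigma^p$, equals $(1+o(1))\Psi(W_M,\sigma)$. All these approximations are uniform in $\rho\in(0,1]$ after division by $\rho^2$.

The first term on the right of (6.7) is therefore $\mathsf b\,\nu(E)\big(\mathbb E\mathcal L\phi(X_a)+o(1)\big)$. We conclude with (6.1). ∎

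## 7. Deducing Theorems 1.1 and 1.2

Set $T=\frac d2\log N$, $t=T-3dw$, $t'=T+2w$ and $\pi=\hat W_N/W_N$. If $N$ is odd, we translate space by a unit vector. We restart time at $N$, so that $W_\infty/W_N=Z(\pi)$.

By Lemma 3.1 and Section 3.2, $\pi$ is spread between $t$ and $t'$ outside a negligible event. Since $W_\infty>0$, the probability of that event tends to $0$. We use the notation $k,k',Y^*$ of Lemma 3.2.

*Proof of Theorem 1.1.* For $x\in\Lambda_{t'-w}$, let
$$X^x=T^{1/p}\big(Z^{(k)}(g_k(\cdot-x))-1\big),\qquad X^*=T^{1/p}(Y^*-1).$$
By Lemma 3.2(i), $T^{1/p}(Z(\pi)-1)-\sum_x\pi(x)X^x$ tends to $0$ in probability.

Let $\tilde X^x$ be the conditional expectation of $X^x$ given the environment after time $k'$. It is at negligible $L^q$ distance from $X^*$. With $\varepsilon=T^{-1/p}$, the variables $X^x$ and $\tilde X^x$ have the laws of $X_t$ and $X_{t'}$. Hence, by (2.9),
$$\mathbb E\big[\phi(X^x)-\phi(\tilde X^x)-\phi'(\tilde X^x)(X^x-\tilde X^x)\big]\to0$$
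for every test function. Take $\phi$ convex, with $\phi''=1$ on $[-K-2,K+2]$. We obtain
$$\sup_x\mathbb E\big[|X^x-X^*|;\ |X^*|\le K\big]\to0 .$$
Since $X^*$ is tight, averaging against $\pi$ shows that
$$T^{1/p}(W_\infty/W_N-1)-X^*\to0\qquad\text{in probability}.$$
The variable $X^*$ is independent of $\mathcal F_N$, and it converges in law by Proposition 2.6. Both $\xi$ and $W_\infty$ are limits of $\mathcal F_N$-measurable variables, so the convergence holds jointly with them. Replacing $T$ by $\log N$ multiplies the Lévy measure by $2/d$, which gives the constant $4/d$. ∎

*Proof of Theorem 1.2.* By Lemma 3.2(ii), $m_q\sim m_q(N)G(T)$. By (2.2), (2.3) and Proposition 2.5,
$$m_q(N)\sim\frac{C_0}{H(T)}\sim\frac{d+2}4\,C_0\log N .$$
It remains to compare $m_q(N)$ with $m=m_p(N)$. By (B.2) below, $m\le CT$, and by (B.3), $m_{p+c/m}(N)\le Cm$. Log-convexity of moments then gives
$$m_q(N)\le m\le e^{C\eta m}\,m_q(N).$$
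Since $\eta m\to0$, the theorem follows. ∎

## Appendix A. Proof of Proposition 2.1

The statement is of the same type as Kesten's theorem on products of random matrices [K]. We prove it with a maximum principle in the style of Choquet and Deny. All vectors in this appendix are nonnegative.

*Step 1: Harmonic functions.* Weak $L^p$ is normable, so Theorem B gives
$$\mathbb P\big(\sup_n\|v_n\|>u\big)\le C(\|v\|/u)^p.\tag{A.1}$$
Let $h$ be a subsequential limit, as $q\uparrow p$, of the locally equicontinuous functions $v\mapsto\frac{p-q}p\mathbb EZ(v)^q$. It has the properties listed in the first sentence of the proposition. In particular $c\|v\|_\infty^p\le h(v)\le C\|v\|^p$.

We call a translation invariant function $f$ *harmonic* if:

- $f(0)=0$ and $|f(v)-f(v')|\le\|v-v'\|\max(\|v\|,\|v'\|)^{p-1}$;
- $f(v)=\mathbb E[f(v_\tau);\tau<\infty]$ for every stopping time $\tau$ such that $\|v_n\|\le1$ for all $n<\tau$.

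Let $F(v)=\mathbb E(Z(v)-1)_+$. Small linear combinations of $F$ and $h$ are harmonic. The Lipschitz bound for $F$ follows from (A.1). The second property holds because $Z(v)\le1$ on $\{\tau=\infty\}$.

Let $T_0=0$, and let $T_{i+1}$ be the first time after $T_i$ at which the mass is at least $2\|v_{T_i}\|$. Then $\|v_{T_{i+1}}\|\le2B\|v_{T_i}\|$. We call $v$ *localized* if $\|v\|_\infty\ge\delta_0\|v\|$. By (3.4) and Doob's inequality, we can fix $\delta_0>0$ so that every non-localized $v$ satisfies
$$\mathbb E[\|v_{T_1}\|^r;T_1<\infty]\le\tfrac12\|v\|^r,\qquad r\in\{p,p+2\}.\tag{A.2}$$

*Step 2: Forcing the environment.* Choose $z_-<1<z_+$ in the support of $\zeta$. Let $\mathsf B_R$ be the value of $A_1A_2$ when $\zeta_{n,x}=z_+$ for $|x|_\infty\le R$ with $n+|x|_1$ even, and $\zeta_{n,x}=z_-$ elsewhere.

This operator is a positive finite-rank perturbation of $z_-^2P^2$. It is irreducible and aperiodic on the even sites. For $R\ge R_0$, its spectral radius $\lambda_R$ exceeds $1$. By the Perron–Frobenius theorem for quasi-compact operators, $\lambda_R^{-m}\mathsf B_R^m$ converges in norm on $\ell^1$ to a rank-one operator. The entries of this limit are positive on the even sites. Also, $\lambda_R$ is strictly increasing in $R$ and bounded. Let $\psi$ be the left eigenvector of $\mathsf B_{R_0}$ with $\|\psi\|=1$.

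If $\mathsf B$ is a product of such operators, of total duration $n$, then for all $v$,
$$\mathbb P\big(\|v_n-v\mathsf B\|\le4\|v\|\big)\ge c_{\mathsf B}>0.\tag{A.3}$$
To see this, let $R$ be the largest radius in $\mathsf B$. Force $\zeta$ to be close to the prescribed values on $[1,n]\times\{|x|_\infty\le R+2n\}$. The part of $v$ within distance $R+n$ then produces an error at most $\|v\|$. The rest of $v$ sees only weights of conditional mean at most $1$. By Markov's inequality, it produces an error at most $3\|v\|$ with conditional probability at least $1/2$.

We also need the following fact:
$$\text{for }\delta>0\text{ and }s\ge s_0(\delta),\text{ some product }\mathsf B\text{ satisfies }\|\psi\mathsf B-s\psi\|\le\delta s.\tag{A.4}$$
The ratios $\log\lambda_R/\log\lambda_{R_0}$ take infinitely many values in a bounded interval. So for a suitable $R$, the group generated by $\log\lambda_R$ and $\log\lambda_{R_0}$ is $\delta/10$-dense in $\mathbb R$. The products $\mathsf B_R^m\mathsf B_{R_0}^{m'}$, with $m$ and $m'$ large, then give (A.4).

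*Step 3: A maximum principle.*

**Lemma A.1.** *For every $\delta>0$ there is $K$ with the following property. Let $f$ be harmonic and $s\le1/K$. If $f(u\psi)\le0$ for all $u\in[s,Ks]$, then $f(v)\le C\delta\|v\|^p$ whenever $\|v\|\le s$.*

*Proof.* We may assume that $\delta$ is small. Stopping when the mass first reaches $s$ and using (A.1), we may also assume that $\|v\|\in[s,Bs]$.

Let $\tau$ be the first time at which $\|v_n\|\ge s$ and $v_n/\|v_n\|$ is within $\delta$ of a translate of $\psi$. Then $h(v_\tau)\ge c\|v_\tau\|^p$. Since $h(v_n)$ is a martingale,
$$\mathbb E[\|v_\tau\|^p;\tau<\infty]\le C\|v\|^p .$$
Suppose that $v_n$ is localized and has mass at least $s$. Apply (A.3) to a high power of $\mathsf B_{R_0}$, centered at the heaviest site of $v_n$. This shows that $\tau\le n+m_\delta$ with conditional probability at least $c_\delta$. Consequently
$$\sum_n\mathbb E\big[\|v_n\|^p;\ n<\tau,\ \|v_n\|\ge s,\ v_n\text{ localized}\big]\le C_\delta\,\mathbb E[\|v_\tau\|^p;\tau<\infty]\le C_\delta\|v\|^p .$$
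With (A.2), this gives $\sum_i\mathbb E[\|v_{T_i}\|^p;T_i<\tau]\le C_\delta\|v\|^p$. So one term of index $i\le i_\delta$ is at most $\delta\|v\|^p$.

Take $K=B(2B)^{i_\delta}$ and stop at $\min(\tau,T_i)$. The mass is at most $Ks$ up to that time. If we stop at $\tau$, the assumption and the Lipschitz bound give $f(v_\tau)\le\delta\|v_\tau\|^p$. Otherwise we use $f(v_{T_i})\le\|v_{T_i}\|^p$. The lemma follows. ∎

*Step 4: Convergence.* Let $\bar c=\limsup_{u\to0}F(u\psi)/h(u\psi)$ and $f=\bar ch-F$. Lemma A.1 gives $f(v)\ge-o(\|v\|^p)$ as $\|v\|\to0$.

Choose $u_k\to0$ with $f(u_k\psi)=o(u_k^p)$. For fixed $\mathsf B$, harmonicity, the above lower bound and (A.3) yield
$$f(u_k\psi\mathsf B)\le o(u_k^p)+Cu_k^p\,(\|\psi\mathsf B\|+4)^{p-1}.$$
Fix $\delta$, then the corresponding $K$, and then a large $s$. By (A.4) and compactness, $f(u\psi)\le C\delta u^p$ for all $u\in[su_k,Ksu_k]$, once $k$ is large. Applying Lemma A.1 to a multiple of $f-C\delta h$ shows that $f(v)\le C\delta\|v\|^p$ near $0$. Hence
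$$F(v)=\bar c\,h(v)+o(\|v\|^p)\qquad\text{as }\|v\|\to0 .\tag{A.5}$$
The identity $\mathbb EZ(v)^q=q(q-1)\int_0^\infty u^{q-1}F(v/u)\,du$ shows that $\bar c=1/(p-1)$.

It remains to make the error relative. Let $\|v\|=1$. Stop at the first time $\tau=T_i$ at which the vector is localized or has mass at least $\sqrt u$. By (A.5),
$$|u^pF(v/u)-\bar ch(v)|\le o(1)\,\mathbb E[\|v_\tau\|^p;\tau<\infty].$$
Localized states contribute at most $Ch(v)$ to the last expectation. By (A.2) with $r=p+2$, the other states contribute at most $C/u$. This proves (2.1). ∎

## Appendix B. Proofs of Lemma 3.1 and Proposition 2.2

*Proof of Lemma 3.1.* We begin with an energy estimate, in the spirit of [CH]. Taylor's formula gives
$$m_q(n+1)-m_q(n)\asymp\mathbb E\big[\|\hat W_nP\|_2^2\,W_n^{q-2}\big]\le\alpha_q(n).\tag{B.1}$$
Let $K\ge1$, $k=\lfloor N/K\rfloor$ and $m=m_q(4N)$. Set $\Phi(v)=\|vP^k\|_2^2\,\|v\|^{q-2}$. Since $\|vP^k\|_2\le\|g_k\|_2\|v\|$, Taylor's formula also gives
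$$\mathbb E\Phi(\hat W_{n+1})\le\mathbb E\Phi(\hat W_nP)+C\|g_k\|_2^2\big(m_q(n+1)-m_q(n)\big).$$
For a probability vector $f$, Nash's inequality reads $\|f\|_2^2-\|fP\|_2^2\ge c\|f\|_2^{2p}$. We apply it to $f_n=\hat W_nP^k/W_n$ and sum over $n<2N$. We find $n\in[N,2N)$ such that
$$\mathbb E\big[W_n^q\|f_n\|_2^{2p}\big]\le Cm\,K^{d/2}N^{-dp/2}.$$
Since $\|f_n\|_q^q\le\|f_n\|_2^{2(q-1)}$, Hölder's inequality gives
$$\mathbb E\|\hat W_nP^k\|_q^q\le Cm\,K^{\gamma/p}N^{-\gamma}.$$

Now average out the layers in $(n,n+k]$ from $\hat W_{n+k+N}$. By (3.1), (3.2) and [vBE], the error satisfies
$$\mathbb E\|\text{error}\|_q^q\le C\sum_{i=n}^{n+k-1}\alpha_q(i)\,\alpha_q(N)\le Cmk\,\alpha_q(N)^2 .$$
Set $\Gamma(N)=N^\gamma\alpha_q(N)$. Using (3.1) twice more, we obtain
$$\Gamma(4N)\le Cm^3N^{(1-\gamma)_+}\big(K^{\gamma/p}+\Gamma(N)^2/K\big).$$
For $q$ near $p$, the exponent $\gamma/p$ stays below a constant smaller than $1$. Optimizing in $K$, the parenthesis is at most $2\max(1,\Gamma(N))^{1-c}$. Iteration proves the lemma along powers of $4$, and (3.1) extends it to all $n$. ∎

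*Proof of Proposition 2.2: the upper bound.* Let $m=m_p(N)$. We have
$$\|\hat W_NP^{N^4}-W_Ng_{N+N^4}\|\le CW_N/N,\qquad\mathbb Eh(\hat W_NP^{N^4})\le\mathbb Eh(\hat W_N)=C_0 .$$
Therefore
$$h(g_{N+N^4})^{1/p}\le(C_0/m)^{1/p}+C/N .\tag{B.2}$$

Next we use Gehring's argument. Let $W^*=\max_{n\le N}W_n$. The Markov property and Doob's inequality give
$$\mathbb E[(W^*)^p;W^*>u]\le Cm\,u^p\,\mathbb P(W^*>u),\qquad u\ge1 .$$
Integrating against $\delta u^{\delta-1}du$, we get $\mathbb E(W^*)^{p+\delta}\le Cm+Cm\delta\,\mathbb E(W^*)^{p+\delta}$. Hence
$$m_{p+\delta}(N)\le Cm\qquad\text{for }\delta=c/m .\tag{B.3}$$

Take $q=p+\delta$. By (B.1) and Lemma 3.1,
$$m_q(n+1)-m_q(n)\le Cm_q(n)^C\,n^{-1-d\delta/2}.$$
By Theorem B, $m_q(n)$ is unbounded, so it must double after time $N$. This requires $Cm^C\delta^{-1}N^{-d\delta/2}\ge1$. Hence $m\ge c\log N/\log\log N$, and (B.2) gives the upper bound.

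*The lower bound.* Let $L=\log N$, $q=p-L^{-2}$ and $k=\lfloor\sqrt N\rfloor$. We show that $h(g_k)\ge L^{-C}$. We may assume that $h(g_k)\le L^{-2}$, so that $\mathbb EZ(g_k)^q\le C$ by (2.2).

Let $N\le n\le2N$. By (3.3) and Lemma 3.1,
$$cL^2\le m_q\le Cm_q(n)\,\mathbb EZ(g_k)^q+Cm_q^2\,k\,\alpha_q(n)\le Cm_q(n)+o(1).$$
On the other hand, $\mathbb E\min(W_n,N^{2d})^q\le CL$ by Theorem B. Thus $\mathbb E(W_n-N^{2d})_+^q\ge cL^2$.

Let $v$ be the uniform probability on a cube of radius $2L^2\sqrt N$, and let $\mathsf V$ be the volume of the cube. Let $x$ lie in the concentric cube of half the radius. By time reversal, $\mathsf V\,(v_nP)(x)$ is a copy of $W_n$ from which a set of paths of probability at most $Ce^{-cL^4}$ has been removed. Interpolation between $L^1$ and $L^{(p+q)/2}$ shows that the removed part tends to $0$ in $L^q$. Hence
$$\sum_{n\le2N}\sum_x\mathbb E\big[(v_nP)(x)^q;\ (v_nP)(x)>N\big]\ge cN\,\mathsf V^{1-q}\ge L^{-C}.$$
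We bound the same sum from above by stopping when the mass first exceeds $N$. By (2.2) and Lemma 3.1, it is at most
$$\mathbb P\big(\sup_n\|v_n\|>N\big)\,(BN)^q\sum_{n\le2N}\alpha_q(n)\le L^C\big(h(v)+1/N\big).$$
So $h(v)\ge L^{-C}$. Finally $\|v-vP^k\|\le CN^{-1/4}$ and $h(vP^k)\le h(g_k)$, which gives $h(g_k)\ge L^{-C}$. ∎
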